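\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\Tag}{\mathrm{tag}}
\newcommand{\pad}{\mathrm{pad}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\pub}{\mathrm{pub}}
\DeclareMathOperator{\tr}{tr}

\title{Optimal Quantum Communication Lower Bounds for\\ Approximate Nash Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a fixed $\epsilon>0$, finding an $\epsilon$-approximate Nash equilibrium of an $N\times N$ game requires $\Omega(N^2)$ qubits of communication, even with shared entanglement. Below this threshold, the best success probability achievable with $c$ qubits is $(c/N^2)^{\Theta(\log N)}$. This is also what one gets by sending random columns of a payoff matrix.
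\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Can two players find an approximate Nash equilibrium by any method substantially better than showing each other their payoffs? We ask this about the following problem, where $\epsilon>0$ is a small constant and payoffs have constant precision.
\begin{itemize}[itemsep=0pt]
\item {\bf Alice} knows a matrix $A\in[0,1]^{N\times N}$.
\item {\bf Bob} knows a matrix $B\in[0,1]^{N\times N}$.
\item {\bf Output:} each player names a mixed strategy, and the pair must be an $\epsilon$-approximate Nash equilibrium of $(A,B)$.
\end{itemize}
Here is a naive protocol with a budget of $c$ bits. Alice sends as many random columns of $A$ as she can, and Bob looks for an approximate equilibrium that uses only these columns. Since $O(\log N)$ columns suffice~\cite{LMM03}, he succeeds with probability $(c/N^2)^{O(\log N)}$.

G\"o\"os and Rubinstein~\cite{GR18} proved that classical protocols with constant success probability need $N^{2-o(1)}$ bits, and $N^{a+b-o(1)}$ bits for $N^a\times N^b$ games. Their theorem leaves room for a saving of $N^{o(1)}$, for a polynomial quantum speedup, and for cheap protocols that succeed with inverse polynomial probability. We rule out all three.

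\begin{theorem}\label{thm:main}
There is an $\epsilon>0$ with the following property. For all constants $a,b>0$, finding an $\epsilon$-approximate Nash equilibrium of an $N^a\times N^b$ game has quantum communication complexity $\Theta(N^{a+b})$, even with unlimited shared entanglement. Moreover, for some $\delta=\delta(a,b)>0$ and all $1\le c\le\delta N^{a+b}$, the optimal success probability of a $c$-qubit protocol is
\[
\big(c/N^{a+b}\big)^{\Theta(\log N)},
\]
and the same holds for classical $c$-bit protocols.
\end{theorem}

The lower bounds come from a single estimate, which does not need the dimensions to be polynomially related.

\begin{theorem}\label{thm:tech}
There are absolute constants $\epsilon,\kappa,C>0$ such that the following holds for all $2\le M\le N$ and $M^{-1/2}\le\rho\le1$. Every entanglement-assisted protocol that exchanges at most $\rho MN$ qubits finds an $\epsilon$-approximate Nash equilibrium of some $M\times N$ game with probability at most $N^{C}\rho^{\kappa\log M}$.
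\end{theorem}

For very unbalanced games, quantum messages do save more than a constant factor over sending a whole matrix. Theorem~\ref{thm:tech} determines the saving.

\begin{corollary}\label{cor:unbalanced}
For some constant $C'$ and all $2^{C'\sqrt{\log N}}\le M\le N$, the quantum communication complexity for $M\times N$ games is, up to constant factors, $MN\cdot2^{-\Theta(\log N/\log M)}$.
\end{corollary}

As in~\cite{GR18}, the constant $\epsilon$ is very small, and we do not try to optimize it.

\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
\bf Protocols & \bf Success probability & \bf Lower bound & \\
\midrule
classical & $2/3$ & $N^{\Omega(1)}$ & \cite{BR17}\\
classical & $2/3$ & $N^{2-o(1)}$ & \cite{GR18}\\
quantum, with entanglement & $1/\mathrm{poly}(N)$ & $\Omega(N^2)$ & Theorem~\ref{thm:main}\\
quantum, with entanglement & $N^{-o(\log N)}$ & $N^{2-o(1)}$ & Theorem~\ref{thm:main}\\
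\bottomrule
\end{tabular}
\caption{Communication lower bounds for $N\times N$ games and a fixed $\epsilon>0$.}
\end{table}

\subsection{Background}

Communication lower bounds limit how fast players who know only their own payoffs can reach an equilibrium~\cite{CS04,HM10}. A bound for constant success probability says that no such process is both fast and reliable. Theorem~\ref{thm:main} says more. On the hard games, a process that exchanges $N^{1.99}$ bits or qubits reaches an approximate equilibrium with probability $N^{-\Omega(\log N)}$. Up to the constant in the exponent, this is no better than guessing.

\subsection{Related work}

\paragraph{Approximate equilibria.}
The first polynomial communication lower bound is due to Babichenko and Rubinstein~\cite{BR17}. The bound of~\cite{GR18} is the strongest published one that we know of; see~\cite{Liu26} for a recent account. For large constant $\epsilon$ there are polylogarithmic protocols~\cite{CDF19}. The quantity $N^{\log N}$ also appears in lower bounds for oblivious algorithms~\cite{DP09} and, under complexity assumptions, for running time~\cite{Rub16,Gol26}.

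\paragraph{Quantum communication.}
We build on the quantum cut-and-paste argument of~\cite{JRS03}, in the form used to plant one correlated pair of values in~\cite{ATYY17,SdW19,ABT19}. We plant polynomially many pairs one after another, in the spirit of lower bounds for pointer jumping~\cite{KNTZ07}. Our reduction to nearly maximal entanglement follows an idea of Coudron and Harrow~\cite{CH19}.

\paragraph{Extracting randomness.}
Deriving short keys from a long, partly leaked string is the theme of bounded-storage cryptography~\cite{Mau92}. Sampling positions \emph{independently of the string} preserves its entropy rate against quantum side information~\cite{KR11,BRW08}. We need a version in which the sampled positions depend on the string.

\subsection{Definitions}

Mixed strategies form an \emph{$\epsilon$-approximate Nash equilibrium} ($\epsilon$-ANE) if no player gains more than $\epsilon$ in expectation by deviating. A quantum protocol starts from a finite-dimensional shared pure state that is independent of the inputs. In each step one player applies a unitary, controlled by that player's input, and sends one qubit. The outputs come from local projective measurements. Success probability is taken in the worst case over inputs, and communication complexity refers to success probability $2/3$. Logarithms are in base two.

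\section{Technical Overview}

Like~\cite{BR17,GR18}, we go from a path problem to a Brouwer function and then to a game. Their path problem will not do for us. Its solutions are certified by $O(1)$ input symbols, and a quantum walk finds such certificates with a polynomial speedup~\cite{Amb07}. We need certificates that involve logarithmically many rows and columns of a payoff matrix, and we may enlarge the game only by a constant factor.

\subsection{The four steps}

\paragraph{Step 1: Keys from random tables (Section~\ref{sec:keys}).}
Let Alice's payoffs contain a random $0/1$ table. If Bob mixes over $\Theta(\log N)$ columns, her best responses are the rows that are $1$ on all of them. The names of $\Theta(\log N)$ such rows form a \emph{key} of $\Theta(\log^2N)$ bits. We show that, for random columns, the key has high min-entropy given $\rho N^2$ qubits of information about the table, up to an error $\rho^{\Omega(\log N)}$. There are many best responses, but a short \emph{hint} singles out the intended ones.

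\paragraph{Step 2: An encrypted list (Section~\ref{sec:list}).}
We publish a doubly linked list with $\Theta(\rho N^2/\log^2N)$ nodes. Each node is encrypted with keys from both players' tables, and contains the addresses and hints for its neighbors' keys. We show that a protocol pays $\Omega(\log^2N)$ qubits for every node that it advances. The main difficulty is to keep the errors of successive cut-and-paste steps from growing exponentially.

\paragraph{Step 3: A Brouwer function (Section~\ref{sec:brouwer}).}
We decrypt a node by a constant number of error-tolerant operations on the rows and columns of $\Theta(\log N)\times\Theta(\log N)$ arrays. This gives a function whose approximate fixed points all reveal the last node.

\paragraph{Step 4: The game (Section~\ref{sec:game}).}
Alice's best responses carry out the row operations, and Bob's carry out the column operations. The action sets of the different operations are added rather than multiplied.

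\subsection{Parameters and conventions}

Fix $M,N,\rho$ as in Theorem~\ref{thm:tech}, and let $c=\lceil\rho MN\rceil$. We may assume that $M$ is large, that $\rho$ is below any constant we choose, and that $\log N\le\log^2M$. Otherwise the bound is trivial for a suitable $C$.

An absolute constant $r\ge1000$ is fixed in Section~\ref{sec:listdef}. Put $\gamma=1/(2r)$. Let $K$ and $L$ be the largest multiples of $800r$ not exceeding $(\log N)/2000$ and $(\log M)/2000$ respectively, and set
\[
n=80K,\qquad m=80L,\qquad h=KL/256 .
\]
We write $\polylog$ for $(\log M)^{O(1)}$. A quantity is \emph{negligible} if it is at most $N^{O(1)}\rho^{\Omega(\log M)}$. Negligible quantities include $2^{-\Omega(KL)}$. They are closed under square roots and under multiplication by $N^{O(1)}=2^{O(K+L)}$.

For Hermitian operators, $\preceq$ is the semidefinite order and $\one[D>\lambda]$ is a spectral projector. A \emph{contraction} has operator norm at most $1$.

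For $k\in\{K,L\}$ fix a systematic binary linear code $C_k$ of dimension $k$, length $(1+\gamma)k$ and distance $\Omega(k)$. For $X\in\{0,1\}^{K\times L}$, let $[X]$ be its encoding in $C_K\otimes C_L$. Fix also a $(k/16)\times k$ generator matrix $E_k$ of a binary code of distance at least $k/4$. These codes exist by the Gilbert--Varshamov bound.

\section{Keys from Random Tables}\label{sec:keys}

\subsection{Definitions}

An \emph{Alice-table} is a $0/1$ matrix $x$ with rows $[K]\times[G]\times[R]$ and columns $[L]\times[Q]$. Here $R=2^{(1+\gamma)L}$, and $G,Q$ are the largest powers of two with $KGR\le M$ and $LQ\le N$. Thus the rows form $K$ \emph{classes}, each with $G$ \emph{groups} of $R$ rows, and the columns form $L$ classes. We write $x_u$ for row $u$ and $|x|=\Theta(MN)$ for the number of entries. A \emph{Bob-table} is defined by exchanging $(M,L)$ with $(N,K)$. Everything in this section holds for Bob-tables with the same proofs.

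An \emph{address} $s=(g,V)\in[G]^K\times[Q]^L$ chooses one group in each row class and one column in each column class. Addresses are always uniformly random. A row is \emph{perfect} if it is $1$ on all the chosen columns. The \emph{selection} $U=(u_1,\dots,u_K)\in[R]^K$ consists of an independent, uniformly random perfect row from each chosen group. If a group has no perfect row, we take any of its rows at random.

A table is \emph{typical} if it satisfies the following two conditions.
\begin{enumerate}[label=(T\arabic*),itemsep=0pt]
\item For every $V$, every group has at least $2^{\gamma L-1}$ perfect rows.
\item For every choice of one row per class, each column class has at most $2^{1-K}Q$ columns that are $1$ on all these rows.
\end{enumerate}
By Chernoff bounds and a union bound over $2^{\polylog}$ events, a uniformly random table is typical except with probability $\exp(-M^{\Omega(1)})$.

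For a row vector $z$, let $w(z,V)=2^L$ if $z$ is $1$ on all of $V$, and $w(z,V)=0$ otherwise. For typical $x$ and a row $u$ of the $i$-th chosen group, (T1) gives
\begin{equation}\label{eq:row}
\Pr[u_i=u\mid x,s]\le 2w(x_u,V)/R .
\end{equation}
Averaging over $s$ and using (T2), every tuple of $K$ rows is selected with probability at most
\begin{equation}\label{eq:tuple}
G^{-K}(2^{L+1}/R)^K(2^{1-K})^L=2^{K+L}(GR)^{-K}.
\end{equation}

By \emph{side information} we mean positive semidefinite operators $\sigma_x$ on some $\mathbb{C}^d$, one for each table $x$, such that
\begin{equation}\label{eq:side}
\sum_x\tr\sigma_x\le1,\qquad \sigma_x\preceq 2^{\Delta-|x|}I/d,\qquad \Delta=O(\rho MN).
\end{equation}
The main lemma of this section says that side information cannot confine $U$ to a short ``quantum list''.

\begin{lemma}\label{lem:tests}
Let $\Lambda_{s,U}$ be projectors with $R^{-K}\sum_U\Lambda_{s,U}\preceq2^{-KL/100}I$ for every $s$. Then, for any side information,
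\[
\sum_{x\text{ typical}}\ \E_s\ \E_{U\mid x,s}\tr(\Lambda_{s,U}\sigma_x)\quad\text{is negligible.}
\]
\end{lemma}

Increasing $\Delta$ if necessary, write $\Delta=\eta^2|x|$ with $\rho\le\eta^2=O(\rho)$. Fix $\gamma_0\in(0,1/2)$ with binary entropy at most $1/4000$, and put $\lambda=4^L\eta^{\gamma_0L/2}$. Then $\lambda\le 1$ is negligible, $1/\lambda\le2^{\polylog}$, and $\eta Q\ge M^{\Omega(1)}$.

\subsection{One row}

Conditioning a row to be perfect can increase an expectation by a factor $2^L$. The next lemma says that the increase is far smaller outside a subspace that is rare for random rows.

\begin{lemma}\label{lem:onerow}
Let $\xi$ be a random variable that determines a uniformly distributed $V\in[Q]^L$, and let $T_\xi$ be contractions. There are projectors $\Pi_\xi(z)$, for $z\in\{0,1\}^{L\times Q}$, such that $\E_z\Pi_\xi(z)\preceq2^{-\eta LQ/3}I$ for every $\xi$, and for every $z$,
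\[
\E_\xi\, w(z,V)\,T_\xi^\dagger(I-\Pi_\xi(z))T_\xi\ \preceq\ 2^{L/4000+1}\E_\xi T_\xi^\dagger T_\xi+2^{L+2}\lambda I .
\]
\end{lemma}

\begin{proof}
Expand $w(z,V)=\sum_{J\subseteq[L]}\chi_J(z,V)$, where $\chi_J(z,V)=\prod_{k\in J}(2z_{k,v_k}-1)$. Define
\[
D(z)=\E_\xi\sum_{|J|>\gamma_0L}\chi_J(z,V)\,T_\xi^\dagger T_\xi,\qquad
B=2^{L/4000}\E_\xi T_\xi^\dagger T_\xi+\lambda I .
\]
Take an even $q\in[\eta Q/2,\eta Q]$ and expand $\E_zD(z)^q$. A term $(J_1,\xi_1),\dots,(J_q,\xi_q)$ vanishes unless every entry of $z$ occurs in it an even number of times. For $t\le q$, the probability that $t$ uniform elements of $[Q]$ can be split into equal pairs is at most $(q/Q)^{t/2}$. Hence
\[
\Big\|\E_zD(z)^q\Big\|\le\big(2^L\eta^{\gamma_0L/2}\big)^q=(2^{-L}\lambda)^q .
\]
So $\Pi^0(z)=\one[D(z)>\lambda]$ satisfies $\E_z\Pi^0(z)\preceq2^{-\eta LQ/2}I$.

There are at most $2^{L/4000}$ sets with $|J|\le\gamma_0L$. Therefore the quadratic form of $\E_\xi w(z,V)T_\xi^\dagger T_\xi$ is at most that of $B$ on $\ker\Pi^0(z)$. Let $S=S(z)$ be the projection onto this kernel that is orthogonal for the inner product defined by $B$. Then
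\begin{equation}\label{eq:S}
\E_\xi w(z,V)\,S^\dagger T_\xi^\dagger T_\xi S\preceq S^\dagger BS\preceq B .
\end{equation}
The operator $B(I-S)$ lies between $0$ and $B$, and its range is in that of $\Pi^0(z)$. So $O=T_\xi(I-S)$ equals $T_\xi B^{-1}\Pi^0(z)B(I-S)$, which gives
\[
\E_zOO^\dagger\preceq\|B\|^2\lambda^{-2}2^{-\eta LQ/2}I .
\]
Set $\Pi_\xi(z)=\one[OO^\dagger>\lambda]$. The first assertion follows because $\|B\|^2\lambda^{-3}\le2^{\polylog}$. For the second, write $(I-\Pi_\xi)T_\xi=(I-\Pi_\xi)T_\xi S+(I-\Pi_\xi)O$. The last term has norm at most $\sqrt\lambda$. By~\eqref{eq:S} and $w\le2^L$, the left side in the lemma is at most $2B+2^{L+1}\lambda I$.
\end{proof}

\subsection{Many rows}

We now prove Lemma~\ref{lem:tests}. Put $\theta=2^{L/1000}$ and $\beta=\theta^{-10K}=2^{-KL/100}$. Let $W_i$ be the uniform average of $\Lambda_{s,U}$ over $u_{i+1},\dots,u_K$. It depends on $s,u_1,\dots,u_i$, and we have $W_0\preceq\beta I$ and $W_K=\Lambda_{s,U}$. We decompose the identity according to how this sequence climbs from $\beta$ to $1$.

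\paragraph{Histories.}
A \emph{history} is a sequence of integer \emph{jumps} $y_1,\dots,y_K\ge0$, in which each step with $1\le y_i\le3000$ may also be \emph{marked}. Put $l_0=0$ and $l_i=l_{i-1}+y_i+1$. Let $P_i$ be the spectral projector of $W_i$ for the interval $[0,\beta\theta^{l_i}]$ if $y_i=0$, and for $(\beta\theta^{l_i-1},\beta\theta^{l_i}]$ otherwise.

We define contractions $Z_0=I,Z_1,\dots,Z_K$. The operator $Z_i$ depends on the first $i$ steps of the history, on $s,u_1,\dots,u_i$, and on the first $i$ row classes of $x$. Let $T=P_iZ_{i-1}$. If $y_i=0$ or $y_i>3000$, set $Z_i=T$. Otherwise fix $g$, $u_i$ and the first $i-1$ row classes of $x$. Apply Lemma~\ref{lem:onerow} to $T$ with $\xi=(V,u_1,\dots,u_{i-1})$, distributed as in the selection process. With $\Pi=\Pi_\xi(x_{u_i})$, set
\[
Z_i=P_i\Pi T\ \text{ if step $i$ is marked},\qquad Z_i=P_i(I-\Pi)T\ \text{ if it is not}.
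\]
The operators $Z_K$ sum to $I$ over all histories. If $\Lambda_{s,U}Z_K\ne0$, then $9K\le\sum_iy_i\le10K$. There are $2^{O(K)}$ such histories. By Cauchy--Schwarz, it is enough to show for each of them that
\begin{equation}\label{eq:weight}
\sum_{x\text{ typical}}\ \E_s\ \E_{U\mid x,s}\tr(Z_K\sigma_xZ_K^\dagger)
\end{equation}
is negligible.

\paragraph{Case 1: the unmarked jumps sum to at least $K$.}
The range of $Z_{i-1}$ lies in that of $\one[W_{i-1}\le\beta\theta^{l_{i-1}}]$. For $y_i\ge1$ we have $P_i\preceq W_i/(\beta\theta^{l_{i-1}+y_i})$. Hence
\[
R^{-1}\sum_{u_i}T^\dagger T\preceq\theta^{-y_i}Z_{i-1}^\dagger Z_{i-1}.
\]
Fix a typical $x$ and pass from uniform $u_i$ to the selected one, using~\eqref{eq:row}. If $y_i>3000$, this costs a factor $2^{L+1}=2\theta^{1000}$. If $1\le y_i\le3000$ and the step is unmarked, Lemma~\ref{lem:onerow} shows that it costs a factor $4\theta^{1/4}$ and an additive $2^{L+3}\lambda I$. So every unmarked step satisfies
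\[
\E Z_i^\dagger Z_i\preceq\theta^{-y_i/2}\,\E Z_{i-1}^\dagger Z_{i-1}+2^{L+3}\lambda I .
\]
All steps satisfy $Z_i^\dagger Z_i\preceq Z_{i-1}^\dagger Z_{i-1}$. Thus~\eqref{eq:weight} is at most $\theta^{-K/2}+K2^{L+3}\lambda$, which is negligible.

\paragraph{Case 2: the marked jumps sum to at least $8K$.}
Now at least $K/400$ steps are marked. We first remove the dependence on the address. For a row $u$ of the table in class $i$, let $\Gamma_u$ be the sum of $Z_i^\dagger Z_i$ over all relevant histories with step $i$ marked, and over all possible $s,u_1,\dots,u_i$ that select row $u$. Put $\hat\Pi_u=\one[\Gamma_u>\lambda]$. This projector depends only on $x_u$ and on the earlier row classes. The sum has $2^{\polylog}$ terms, so
\[
\E_{x_u}\hat\Pi_u\preceq2^{-\eta LQ/4}I .
\]
If step $i$ is marked and selects $u$, then $\|Z_K(I-\hat\Pi_u)\|\le\sqrt\lambda$. By telescoping, any product $\hat\Pi$ of at most $K$ such projectors satisfies
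\begin{equation}\label{eq:insert}
\|Z_K-Z_K\hat\Pi\|\le K\sqrt\lambda .
\end{equation}

Let $H=KGR$ be the number of rows, and let $D_x=\sum_u\hat\Pi_u$. Apply the Golden--Thompson inequality to one row at a time, starting with the last class, as in~\cite{AW02}. For uniform $x$ this gives $\E_x\tr2^{(\eta LQ/4)D_x}\le2^Hd$. Hence the expected rank of $\one[D_x>12\eta H]$ is at most $d2^{H-3\Delta}\le d2^{-2\Delta}$. It follows that every family $\sigma'_x$ obeying~\eqref{eq:side} satisfies
\[
\sum_x\tr(D_x\sigma'_x)\le12\eta H\sum_x\tr\sigma'_x+H2^{-\Delta}.
\]
So among any $K/800$ classes there is one with the following property. Replacing $\sigma'_x$ by $\E_u\hat\Pi_u\sigma'_x\hat\Pi_u$, for $u$ uniform in that class, reduces the total trace from $t$ to $O(\eta t+2^{-\Delta})$. The new family again obeys~\eqref{eq:side}.

Starting from $\sigma_x$, do this $K/800$ times, always with a marked class that has not yet been used. For independent uniform rows in these classes, the resulting product $\hat\Pi$ satisfies
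\[
\sum_x\E\tr(\hat\Pi\sigma_x\hat\Pi^\dagger)\le2^{O(K)}\big(\eta^{K/800}+2^{-\Delta}\big).
\]
By~\eqref{eq:tuple}, passing to the selected rows of a typical table costs a factor $2^{K+L}$. Together with~\eqref{eq:insert}, this shows that~\eqref{eq:weight} is negligible, and proves Lemma~\ref{lem:tests}.\qed

\subsection{Smoothing and hashing}

\begin{corollary}\label{cor:smooth}
Given side information, let $\sigma_{s,U}=\sum_{x\text{ typical}}\Pr[U\mid x,s]\,\sigma_x$. There are projectors $\Lambda_{s,U}$ and a density operator $\tilde\sigma$ such that $\E_s\sum_U\tr(\Lambda_{s,U}\sigma_{s,U})$ is negligible and
\[
(I-\Lambda_{s,U})\,\sigma_{s,U}\,(I-\Lambda_{s,U})\preceq N^{O(1)}2^{KL/100}R^{-K}\tilde\sigma .
\]
If all $\sigma_x$ are block diagonal, then so are $\Lambda_{s,U}$ and $\tilde\sigma$.
\end{corollary}

\begin{proof}
Let $\bar\sigma=\sum_{x\text{ typical}}\sigma_x$. Put $P_0=\one[\bar\sigma\le1/d]$ and $P_b=\one[2^{b-1}/d<\bar\sigma\le2^b/d]$ for $1\le b\le\lceil\Delta\rceil$. With $\mu=2^{KL/100}R^{-K}$, define
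\[
\Lambda_{s,U}=\sum_b\one\big[P_b\sigma_{s,U}P_b>\mu2^b/d\big].
\]
Since $\sum_U\sigma_{s,U}=\bar\sigma$, we have $\sum_U\Lambda_{s,U}\preceq I/\mu$, so Lemma~\ref{lem:tests} applies. The pinching inequality gives $\sigma_{s,U}\preceq(\Delta+2)\sum_bP_b\sigma_{s,U}P_b$. So the left side in the corollary is at most $(\Delta+2)\mu(2\bar\sigma+I/d)$.
\end{proof}

Write each $u_i$ as a string of $(1+\gamma)L$ bits. Its first $2\gamma L$ bits name a \emph{bucket} of $2^{(1-\gamma)L}$ rows within the group. Its last $L$ bits form row $i$ of the \emph{key} $X\in\{0,1\}^{K\times L}$. The \emph{hint} consists of the $K$ bucket names and the non-systematic entries of $[X]$, much like a secure sketch~\cite{DORS08}. It has at most $5\gamma KL$ bits. For Bob-tables we transpose, so that all keys are $K\times L$.

For a \emph{seed} $e\in\{0,1\}^{K\times L}$, define the $h$-bit hash
\[
H_e(X)=E_K\,(e\circ X)\,E_L^{\mathsf T},
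\]
where $\circ$ is the entrywise product and arithmetic is over $\F_2$. The following is a version of quantum privacy amplification~\cite{RK05}.

\begin{lemma}\label{lem:hash}
Suppose $0\preceq\sigma_X\preceq2^{-63KL/64}\sigma$ for all $X$, where $\tr\sigma\le1$ and $\sum_X\tr\sigma_X\le1$. Then
\[
\E_e\sum_{a\in\{0,1\}^h}\Big\|\sum_{X:H_e(X)=a}\sigma_X-2^{-h}\sum_X\sigma_X\Big\|_1\le2^{-5h}.
\]
\end{lemma}

\begin{proof}
By Fourier inversion, the left side is at most $\sum_{\chi\ne0}\E_e\|D_{\chi,e}\|_1$, where $D_{\chi,e}=\sum_X(-1)^{\langle\chi,H_e(X)\rangle}\sigma_X$. We have $\langle\chi,H_e(X)\rangle=\langle e_S,X_S\rangle$, where $S$ is the support of $E_K^{\mathsf T}\chi E_L$. This is a nonzero tensor codeword, so $|S|\ge KL/16$. Hence $\sigma_v=\sum_{X:X_S=v}\sigma_X$ satisfies $\sigma_v\preceq2^{-12h}\sigma$. By H\"older's inequality and Parseval,
\[
\E_e\|D_{\chi,e}\|_1^2\le\E_e\|\sigma^{-1/4}D_{\chi,e}\sigma^{-1/4}\|_2^2=\sum_v\tr(\sigma^{-1/2}\sigma_v\sigma^{-1/2}\sigma_v)\le2^{-12h}.
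\]
Take square roots and sum over the fewer than $2^h$ choices of $\chi$.
\end{proof}

\section{An Encrypted List}\label{sec:list}

\subsection{Definitions}\label{sec:listdef}

An \emph{array} is an $n\times m$ matrix; smaller matrices are padded with zeros. Let $\ell$ be the least power of two that is at least $c/h+4$.

Give each player $r$ independent uniformly random tables. For each $j\in[\ell]$, independently choose an Alice-address $s_j$, a Bob-address $s'_j$ and a seed $e_j$. Make a selection in each of Alice's tables at address $s_j$, and in each of Bob's at address $s'_j$. This gives node $j$ a total of $2r$ keys and $2r$ hints.

\paragraph{Names.}
The \emph{name} $z_j$ of node $j$ is a tuple of binary arrays of two kinds.
\begin{itemize}[itemsep=2pt]
\item \emph{Index arrays.} Write $\ell+j-1$ in binary, so that the leading bit is $1$, and cut it into $K$-bit pieces. Each piece gives an array in which every column is the $C_K$-encoding of that piece.
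\item \emph{Body arrays.} These have the form $[Y]$ for $K\times L$ blocks $Y$. One block is $e_j$. Some blocks hold $s_j$, with the $i$-th group written along row $i$ and the $k$-th column number along column $k$. Others hold $s'_j$, transposed. Finally, four blocks hold each player's $r$ hints. (A hint consists of four rectangles, and since $2\gamma r=1$, one block has room for $r$ translates of each.)
\end{itemize}
The number of arrays in a name can be taken to be an absolute constant that does not depend on $r$. Set $z_0=z_{\ell+1}=0$.

\paragraph{Records.}
For each body array and each of its $n$ row positions, choose an independent uniformly random \emph{tag function} $C_L\to\{0,1\}^m$. Applying these functions row by row to the body of $z$ gives a tuple of arrays $\Tag(z)$. The \emph{record} of node $j$ is
\[
\rec_j=(z_{j-1},\,z_j,\,z_{j+1},\,\Tag(z_j)).
\]
Cut its arrays into $(K/16)\times(L/16)$ \emph{tiles}. We define $r$ to be the number of tiles. Alice's $\pad_j$ has the shape of a record, and its $\nu$-th tile is $H_{e_j}$ applied to the key of node $j$ in her $\nu$-th table. Define Bob's $\pad'_j$ in the same way. The \emph{ciphertext} is
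\[
o_j=\rec_j\oplus\pad_j\oplus\pad'_j .
\]

\begin{center}
\fbox{\begin{minipage}{0.88\textwidth}
\begin{center}\textsc{Encrypted-List}\end{center}
{\bf Input:} Each player receives their own $r$ tables. Both receive $z_1$, the tag functions, and $o=(o_1,\dots,o_\ell)$.\\[3pt]
{\bf Output:} Alice must output $e_\ell$.
\end{minipage}}
\end{center}

\begin{theorem}\label{thm:list}
Every entanglement-assisted $c$-qubit protocol solves \textsc{Encrypted-List} with negligible probability. Also, $o$ is at negligible statistical distance from uniform.
\end{theorem}

The rest of this section proves Theorem~\ref{thm:list}, for any fixed tag functions. We use two standard facts. First, $k$ steps of a protocol act as $\sum_{i=1}^{2^k}A_i\otimes B_i$, where the $A_i$ and $B_i$ are contractions controlled by the respective inputs~\cite{Yao93,Kre95}. Second, if two vectors $\phi,\phi'$, not necessarily normalized, have marginals $\sigma,\sigma'$ on Bob's side, then some unitary $\cU$ on Alice's side satisfies
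\begin{equation}\label{eq:uhlmann}
|\cU\phi-\phi'|^2\le\|\sigma-\sigma'\|_1 .
\end{equation}
This is Uhlmann's theorem combined with the Powers--St{\o}rmer inequality.

\subsection{Flattening the entanglement}

Call a state \emph{flat} if its nonzero Schmidt coefficients are within a factor two of each other. It suffices to treat protocols whose shared state is flat.

To see this, write the shared state as $\Phi=\sum_b\Phi_b$, where $\Phi_b$ collects the Schmidt coefficients in $(2^{-b-1},2^{-b}]$. The success probability is $\langle\Phi|S|\Phi\rangle$, where $S\succeq0$ is an average of sums of $4^c$ product contractions. Viewed as matrices, $\Phi_b$ has trace norm at most $2^{b+1}|\Phi_b|^2$ and $\Phi_{b'}$ has operator norm at most $2^{-b'}$. So
\[
|\langle\Phi_b|S|\Phi_{b'}\rangle|\le4^c\,2^{b+1-b'}|\Phi_b|^2 .
\]
Group the indices $b$ by their residue modulo $3c$, and apply Cauchy--Schwarz across the groups. This gives
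\[
\langle\Phi|S|\Phi\rangle\le3c\Big(\sum_b\langle\Phi_b|S|\Phi_b\rangle+O(2^{-c})\Big),
\]
which is negligible if every flat state has negligible success probability.

\subsection{The real state and two ideal states}

Each array of $\rec_j$ depends only on Alice's hints, only on Bob's hints, or only on indices, addresses and seeds. We can therefore write
\[
o_j=a_j\oplus b_j\oplus\pub_j .
\]
Here $a_j$ is $\pad_j$ plus a function of Alice's hints for nodes $j-1,j,j+1$, and $b_j$ is the analogue for Bob. The term $\pub_j$ is determined by the addresses and seeds of these three nodes. Let $a_0$ and $b_0$ be the two players' hints for node $1$.

Let $\omega_j$ be the randomness used for Alice's selections at node $j$. We give her a register containing her tables and all the $\omega_j$ in uniform superposition, and likewise for Bob. The protocol never reads the $\omega_j$. Once addresses and seeds are fixed, $a_j$ is a function of Alice's register and $b_j$ is a function of Bob's.

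Choose independent uniform strings $\alpha_j,\beta_j$ of the same lengths as $a_j,b_j$, for $0\le j\le\ell$. Run the protocol with $o_j=\alpha_j\oplus\beta_j\oplus\pub_j$, and with $\alpha_0,\beta_0$ as the hints in $z_1$. Define the scaled projectors
\[
P_j=2^{|\alpha_j|/2}\,\one[a_j=\alpha_j],\qquad P'_j=2^{|\beta_j|/2}\,\one[b_j=\beta_j],
\]
and write $P_{>t}=\prod_{j>t}P_j$, and so on. They commute with the protocol.

Vectors are now random variables, depending on the addresses, the seeds, and $\alpha,\beta$. We write $\|\phi\|^2=\E|\phi|^2$. The \emph{real state} $\psi$ is $P_{\ge0}P'_{\ge0}$ applied to the current state of the protocol. Let $\Pi_{\rm win}$ be Alice's final projector for the output $e_\ell$. The scaling cancels the probabilities of $\alpha$ and $\beta$, so the success probability is exactly $\|\Pi_{\rm win}\psi\|^2$ at the end of the protocol.

The addresses, the seeds, $o$, $\beta_0$ and $\alpha_0,\dots,\alpha_\ell$ are independent and uniform, and they determine all the $\beta_j$. Call a vector \emph{$t$-determined} if it is a function of $o,\beta_0,\alpha_0,\dots,\alpha_t$ and of the addresses and seeds of nodes $1,\dots,t+1$. This notion is symmetric between the players. Given these variables and all other addresses and seeds, $\alpha_{>t}$ is uniform, and so is $\beta_{>t}$. Hence
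\begin{equation}\label{eq:iso}
\|P_{>t}\phi\|=\|P'_{>t}\phi\|=\|\phi\|\qquad\text{for $t$-determined $\phi$.}
\end{equation}
The same holds for $P_{t+1}$ and $P'_{t+1}$, and also if $\phi$ depends on further addresses and seeds.

\paragraph{The ideal states.}
Divide the protocol into \emph{phases} $t=1,\dots,\lceil c/h\rceil$ of at most $h$ steps each. Phase $0$ is empty. We define two ideal states $\phi,\phi'$ in which node $t$ is planted only when phase $t$ begins. Both start as $P_0P'_0$ applied to the initial state. At the beginning of phase $t\ge1$, choose a unitary $\cU_t$ on Alice's side that minimizes $|\cU_t\phi-P_t\phi|$, and a unitary $\cV_t$ on Bob's side that minimizes $|\cV_t\phi'-P'_t\phi'|$. Replace
\[
\phi\leftarrow P_t\cV_t\phi,\qquad\phi'\leftarrow P'_t\cU_t\phi',
\]
and then apply the steps of the phase to both vectors. During phase $t$, both are $t$-determined.

We use two states because in $\phi$ nothing acts on Alice's side except the protocol and the $P_j$. This lets us prove the next claim without using any earlier approximation.

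\subsection{The future is hidden}

\begin{claim}\label{cl:hidden}
At any time in any phase $t\ge0$, measure $a_{>t}$ in $\phi$. The joint state of the outcome and Bob's registers is at negligible expected trace distance from the product of a uniform string and Bob's marginal. The symmetric statement holds for $\phi'$.
\end{claim}

\begin{proof}
Write $\phi=W\cV_tP_t\phi^-$, where $\phi^-$ is the state at the end of the previous phase and $W$ is the part of phase $t$ executed so far. For $t=0$, take $W$ and $\cV_0$ to be the identity, and let $\phi^-$ be $P'_0$ applied to the initial state. Averaging over $\alpha_t$ turns $P_t$ into a measurement of $a_t$, whose outcome controls $\cV_t$.

\emph{One tile at a time.} Fix $j>t$ and $\nu\in[r]$. Let $U$ and $X$ be the selection and key of node $j$ in Alice's table $\nu$. Let $Y_0$ consist of her other $r-1$ tables and all her selections for nodes other than $j$. Let $Y$ consist of $Y_0$, her other selections for node $j$, and the hint of $U$. Given the addresses and seeds, tile $\nu$ of $a_j$ is $H_{e_j}(X)$ plus a function of $Y$. All other tiles of $a_{>t}$ are functions of $Y$, and so is $a_t$. By a hybrid argument over at most $r\ell$ tiles, it suffices to show that $H_{e_j}(X)$ is negligibly far from uniform given $Y$ and Bob's registers.

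\emph{The state $\phi^-$ gives side information.} View a state as a matrix with rows indexed by Alice's side, and consider the block of rows for one value of her $r$ tables. Initially the rank is some $d_0$, and by flatness each block has squared operator norm at most $4\cdot2^{-r|x|}/d_0$. Sending a qubit at most doubles both quantities. Alice's controlled unitaries and Bob's unitaries change neither. The scaled projectors do not increase the rank, and together they multiply the squared norm by at most $2^{O(\ell KL)}=2^{O(c)}$. The selections in $Y_0$ also have $O(c)$ bits.

Now restrict Bob's space to the support of his marginal. His registers together with $Y_0$ then satisfy~\eqref{eq:side} for table $\nu$, after dividing by $1+|\phi^-|^2$. Averaging over the $\alpha_i$ one at a time, starting with the last, shows that $\E|\phi^-|^2=1$ and that Alice's tables are uniform on average.

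\emph{Smoothing.} Neither $\phi^-$ nor $Y_0$ depends on $s_j$ or $e_j$, and the register $\omega_j$ has not been touched in $\phi^-$. So Corollary~\ref{cor:smooth} applies. Its projectors act on Bob's registers, controlled by $Y_0$. Put
\[
\tilde\phi=\sum_U\one[\text{table $\nu$ is typical and $U$ is selected}]\,(I-\Lambda_{s_j,U})\,\phi^- .
\]
Then $\|\tilde\phi-\phi^-\|$ is negligible. The remaining evolution preserves the trace, so we may replace $\phi^-$ by $\tilde\phi$.

In $\tilde\phi$, let $\sigma_X$ be the unnormalized state of $Y$ and Bob's registers when the key is $X$. Each $X$ comes from $2^{\gamma KL}$ selections. The hint has at most $5\gamma KL$ bits, and the rest of $Y$ is generated from $Y_0$ and $s_j$ using fresh randomness. Hence, for a density operator $\sigma$,
\[
\frac{\sigma_X}{1+|\phi^-|^2}\preceq N^{O(1)}2^{(-1+1/100+5\gamma)KL}\sigma\preceq2^{-63KL/64}\sigma .
\]

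\emph{The current phase.} Expand $W=\sum_{i\le2^h}A_i\otimes B_i$. For fixed $o$ and $z_1$, the operators $A_i$ do not depend on $e_j$. They also commute with the projectors $\one_{X,Y}$ onto values of $(X,Y)$. Bob's final state for the value $(X,Y)$ is
\[
\sum_{i,i'}B_i\cV_t\ \tr_{\rm Alice}\!\big(A_{i'}^\dagger A_i\one_{X,Y}|\tilde\phi\rangle\langle\tilde\phi|\big)\ \cV_t^\dagger B_{i'}^\dagger .
\]
The outer factors may depend on $e_j$ and $Y$, but not on $X$, and they cannot increase trace norms. Write $A_{i'}^\dagger A_i$ as a combination, with coefficients of modulus one, of four positive semidefinite contractions that commute with every $\one_{X,Y}$. Each of the four gives operators between $0$ and $\sigma_X$ that do not depend on $e_j$. By Lemma~\ref{lem:hash}, the expected distance from uniform is $O(4^h\cdot2^{-5h})$, which is negligible.
\end{proof}

For $t=0$, the claim says that $a_1,\dots,a_\ell$ are nearly uniform given the addresses and seeds. Given these, they are also independent of Bob's values. This proves the second assertion of Theorem~\ref{thm:list}.

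\subsection{Cut and paste}

By Claim~\ref{cl:hidden} and~\eqref{eq:uhlmann}, there is a negligible $\delta$ such that, at any time in phase $t$, each of $P_{>t}\phi$ and $P_{t+1}\phi$ is within $\delta$ of an Alice-unitary applied to $\phi$. The symmetric statement holds for $\phi'$. So at the beginning of phase $t$, each ideal state is multiplied by $\cU_t\cV_t$ up to an error $\delta$. Therefore $\|\phi-\phi'\|\le2\ell\delta$ at all times.

Let $\delta_*=(4\ell+1)\delta$, and write $\approx$ for distance $O(\delta_*)$ with an absolute implied constant. Let $\cU$ and $\cV$ be unitaries on Alice's and Bob's sides, which may depend on all the random variables. Call the pair \emph{good} if
\[
\|\cU\phi-P_{>t}\phi\|\le\delta_*\qquad\text{and}\qquad\|\cV\phi-P'_{>t}\phi\|\le\delta_* .
\]
Good pairs exist at all times: take $\cV$ from $\phi'$ and apply~\eqref{eq:iso} to $\phi-\phi'$. If two pairs satisfy these bounds up to a constant factor, then their vectors $\cU\cV\phi$ agree up to $O(\delta_*)$.

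\begin{claim}\label{cl:paste}
At all times, every good pair satisfies $\|\psi-\cU\cV\phi\|=O(c\,\delta_*)$.
\end{claim}

\begin{proof}
We show that the distance starts at $O(\delta_*)$, and grows by $O(\delta_*)$ with each step and each new phase.

\emph{Start.} Initially $\phi$ does not depend on $o$. Since $\alpha_{>0}$ and $\beta_{>0}$ are independent, we can take $\cV$ independent of $\alpha_{>0}$. Then $\psi=P_{>0}P'_{>0}\phi\approx P_{>0}\cV\phi=\cV P_{>0}\phi\approx\cV\cU\phi$.

\emph{A step.} Suppose Alice applies $W$ and sends a qubit; Bob's steps are symmetric. Let $(\cU,\cV)$ be good before the step, and let $\tilde\cU$ be Alice's half of a good pair after it. The unitary $\cV$ commutes with $W$, so $(\tilde\cU,\cV)$ is good for $W\phi$. Moreover,
\[
W\cU\cV\phi\approx\cV WP_{>t}\phi=\cV P_{>t}W\phi\approx\tilde\cU\cV W\phi .
\]

\emph{A new phase $t$.} Let $(\cU,\cV)$ be good for the old $\phi$. We have $\cV_t\phi\approx P'_t\phi$ by~\eqref{eq:iso}. So the new state $\phi^+=P_t\cV_t\phi$ satisfies $\phi^+\approx\cU_t\cV_t\phi\approx\cU_tP'_t\phi$, and all three vectors are $t$-determined. Using~\eqref{eq:iso} once more,
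\begin{align*}
\cU\cU_t^{-1}\phi^+&\approx\cV_t\cU\phi\approx\cV_tP_{\ge t}\phi=P_{>t}\phi^+,\\
\cV\cV_t^{-1}\phi^+&\approx\cU_t\cV\phi\approx P'_{>t}\,\cU_tP'_t\phi\approx P'_{>t}\phi^+ .
\end{align*}
So $(\cU\cU_t^{-1},\cV\cV_t^{-1})$ is good for $\phi^+$ up to a constant factor. It maps $\phi^+$ to within $O(\delta_*)$ of $\cU\cV\phi$, and $\psi$ has not changed.
\end{proof}

At the end of the protocol, $\psi$ is therefore negligibly far from $\cV P_{>t}\phi$, where $t+1<\ell$. The projector $\Pi_{\rm win}$ commutes with $\cV$ and $P_{>t}$, and $\phi$ is independent of $e_\ell$. So
\[
\|\Pi_{\rm win}\cV P_{>t}\phi\|^2=\|\Pi_{\rm win}\phi\|^2\le2^{-KL}.
\]
This proves Theorem~\ref{thm:list}.\qed

\section{From the List to a Brouwer Function}\label{sec:brouwer}

\subsection{Array circuits}

From now on, $\|\cdot\|^2$ is the mean square entry of a row, column or array, summed over the members of a tuple. An \emph{array circuit} has $O(1)$ gates and may have cycles. Its wires carry arrays with bounded real entries. Scalars are represented by constant arrays, and $u\oplus v$ means $u+v-2uv$. There are four kinds of gates. Each of the last three also has a transposed version, in which $(M,L,m)$ and $(N,K,n)$ are exchanged.

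\begin{itemize}
\item An \emph{entrywise gate} applies an $O(1)$-Lipschitz function to corresponding entries of $O(1)$ arrays. Some of these may be hard-wired binary arrays.

\item An \emph{averaging gate} replaces every entry by the mean of its row.

\item A \emph{code gate} reads $O(1)$ arrays. For each row position $i$ it has a set $\cC_i$ of binary vectors and a map $f_i\colon\cC_i\to\{0,1\}^m$. We require $\sum_i|\cC_i|=O(M)$, and that distinct members of $\cC_i$ are at distance at least $4\kappa_0$ for a constant $\kappa_0>0$. Let $v$ be the member of $\cC_i$ nearest to row $i$ of the input, at squared distance $D$. In row $i$, the gate outputs $D$ and $\chi(D)f_i(v)$. Here $\chi$ is a Lipschitz cutoff that is $1$ on $[0,\kappa_0^2/2]$ and $0$ on $[\kappa_0^2,\infty)$.

\item A \emph{table gate} has a $0/1$ matrix with $O(M)$ rows and $O(N)$ columns. The rows are divided into at most $n$ classes and further into buckets, and each row has a \emph{label} in $\{0,1\}^m$. The columns are divided into between $L$ and $m$ classes.

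A \emph{query} chooses a bucket in each row class and a column in each column class. It is encoded by $O(1)$ arrays. The name of the $i$-th bucket is cut into $L$-bit pieces, whose $C_L$-encodings are written in row $i$ of separate arrays. The number of the $k$-th column is written similarly in column $k$, using $C_K$.

Fix a constant $\tau\in(0,1/2)$ with binary entropy at most $\gamma/2$. A \emph{match} is a row in a chosen bucket that is $1$ on at least a $1-\tau$ fraction of the chosen columns. An array is \emph{admissible} for the query if each row $i$ is a convex combination of the labels of matches in class $i$ and the zero vector. The zero vector is allowed only if the chosen bucket has no perfect row.
\end{itemize}

An assignment to the wires is a \emph{$\xi$-solution} if two conditions hold. Each gate of the first three kinds has its output within $\xi$ of the prescribed value. For each table gate and every query, if the input is at distance $\delta$ from the encoded query, then the output is within $O(\delta+\xi)$ of an admissible array.

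Call a partial function \emph{computable} if it agrees on its domain with an acyclic circuit of gates of the first three kinds. Such a circuit is $O(1)$-Lipschitz on all inputs. We represent an array over $\F_{256}$ by eight binary arrays.

\begin{lemma}\label{lem:tools}
Let $\cC,\cC'$ be linear codes over $\F_{256}$ or $\F_2$, of lengths at most $n,m$ and distances $\Omega(n),\Omega(m)$. The following maps are computable.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $W\mapsto EWF^{\mathsf T}$ on $\cC\otimes\cC'$, for fixed matrices $E,F$ with at most $n,m$ rows respectively.
\item \emph{Cleaning:} the map that sends every array within a small constant distance of a codeword of $\cC\otimes\cC'$ to that codeword.
\item Any array that is an $\F_2$-affine function of the index string, given the index arrays.
\item $([e],[X])\mapsto H_e(X)$, placed at any fixed position in an array.
\end{enumerate}
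\end{lemma}

\begin{proof}
Since $n\cdot256^m\le M$ and $m\cdot256^n\le N$, these codes are small enough for code gates.

(a) Apply $E$ to each column. The rows of the result lie in the $\F_{256}$-span of $\cC'$, which has the same distance. Apply $F$ to each row.

(b) Apply the code gate with the identity map to the columns. If the input is at distance $\delta$ from the codeword, all but an $O(\delta^2)$ fraction of the columns become exact. Every row is then within $O(\delta)$ of its correct value, so the same gate on rows makes all of them exact.

(c) Every column of an index array contains a whole piece of the string. So one code gate computes the contribution of that piece. Add the contributions with $\oplus$.

(d) For every $i\ge1$ there is a function field over $\F_{256}$ of genus less than $g=16^i$ with at least $15g$ rational places~\cite{GS96}. Given $k\in\{K,L\}$, choose $g\in[k,16k]$. Take the functions with pole order at most $2g$ at one rational place and no other poles, and evaluate them at $5g$ other rational places. By Riemann--Roch, this code has dimension more than $g$. Let $D_k$ be a $k$-dimensional subcode in systematic form. Its length is at most $80k$. Entrywise products of two codewords lie in the code $D_k^*$ for pole order $4g$, which has distance at least $g$.

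Use (a) to convert $[e]$ and $[X]$ into the $D_K\otimes D_L$ encodings of $e$ and $X$, and multiply these entrywise. The product lies in $D_K^*\otimes D_L^*$ and has $e\circ X$ in the systematic positions. Apply (a) again.
\end{proof}

\subsection{Reading a record}

Each of the players' $2r$ tables gives a table gate, in which the label of a row is its contribution to the key. The address and hint of node $j$ specify a query to each of these gates.

\paragraph{Dictionaries.}
We store the ciphertexts in $O(1)$ further table gates, one for each array of a record, in the manner of a Bloom filter~\cite{Blo70}. Let $D=\Theta(M/(n2^m))$ be a power of two. Let $\F$ be a field of characteristic two and size $\Theta(N/m)$. Fix distinct $\theta_1,\dots,\theta_m\in\F$ and an additive subgroup $S$ of size $2^{m-6}$. Since $\rho$ is small, there is an injection $j\mapsto(b_j,p_j,p'_j)\in[D]\times\F\times S$ that is $\F_2$-affine in the index string.

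The rows of a dictionary are the triples $(i,b,v)\in[n]\times[D]\times\{0,1\}^m$, with class $i$, bucket $b$ and label $v$. Its columns are $[m]\times\F$. The query of node $j$ chooses bucket $b_j$ in every class, and the columns $(k,\,p_j+\theta_kp'_j)$ for $k\in[m]$. For all $i$ and $j$, we put ones on these columns in row $(i,b_j,v)$, where $v$ is row $i$ of the stored array of $o_j$. All other entries are zero.

\begin{claim}\label{cl:matches}
For any constant $\delta_1>0$, the following hold except with negligible probability.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item For every node $j$ and every table gate, each array that is admissible for the query of $j$ is within $\delta_1$ of the corresponding key or ciphertext array.
\item In the players' $2r$ tables, no query has more than $\log^2N$ matches in one bucket.
\end{enumerate}
\end{claim}

\begin{proof}
Consider an Alice-table; Bob-tables are symmetric. For a fixed query, the expected number of matches in a bucket is at most $2^{-\gamma L/2}$. So $q$ or more matches occur with probability at most $2^{-\gamma Lq/2}$. A union bound over at most $MN^L$ choices gives (ii).

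For (i), call a class bad unless the intended row is perfect and is the only match in its bucket. For a fixed address, the classes are independent. The chosen group has at least $2^{\gamma L-1}$ perfect rows except with probability $2^{-\Omega(L)}$, and in that case~\eqref{eq:row} holds. So a class is bad with probability $2^{-\Omega(L)}$. A $\delta_1^2$ fraction of the classes is bad with probability $2^{-\Omega(KL)}$.

For a dictionary, Theorem~\ref{thm:list} lets us assume that $o$ is uniform. Fix $j$, $i$ and a wrong label $v$. Each queried column is shared with fewer than $2^{m-6}$ other nodes of the same bucket. These sets of nodes are disjoint, because two lines meet at most once. So the queried entries of row $(i,b_j,v)$ are independent, and each is $1$ with probability at most $2^{-6}$. The row is a match with probability at most $2^m2^{-3m}$. Summing over $v$, each class is bad with probability at most $2^{-m}$, independently of the others. A union bound over $j$ finishes the proof.
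\end{proof}

\begin{lemma}\label{lem:read}
There are a constant $\delta_1>0$ and an array circuit with input $z$ and outputs $(f,z^-,z^0,z^+)$ such that, except with negligible probability over the instance, the following hold in every $\xi$-solution with $\xi$ small enough.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item If $\|z-z_j\|\le\delta_1$ for some $j\in[\ell]$, the output is within $O(\xi)$ of $(1,z_{j-1},z_j,z_{j+1})$.
\item For any $z$, either $\|f\|=O(\xi)$, or $(z^-,z^0,z^+)$ is within $O(\xi)$ of $(z_{j-1},z_j,z_{j+1})$ for some $j\in[\ell]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The circuit treats $z$ as a name. It computes all the encoded queries by Lemma~\ref{lem:tools}(a,c) and sends them to the table gates. It extends each returned key $X$ to $[X]$ using the hint in $z$. It then computes both pads by Lemma~\ref{lem:tools}(d), and adds them to the returned ciphertext. Call the result the \emph{decrypted record}. Cleaning its first three parts gives $z^-,z^0,z^+$. (An index array is a codeword of $C_K$ tensored with the repetition code.)

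The circuit also computes a \emph{defect}, which is the sum of the mean squared distances in four tests:
\begin{enumerate}[itemsep=0pt]
\item each column of an index array encodes a possible piece, and each index array equals its row average;
\item each row of a body array lies in $C_L$;
\item each row or column of a computed query is a valid encoding;
\item the last part of the decrypted record equals $\Tag(z)$, as computed by code gates.
\end{enumerate}
Choose constants $\delta_2\gg\delta\gg\delta_1\gg\xi$, in this order. The output $f$ is a Lipschitz function of the defect that is $1$ below $\delta^2/2$ and $0$ above $\delta^2$. No other part of the circuit depends on these constants.

\emph{Near a name.} Suppose $\|z-z_j\|\le\delta_2$. By Claim~\ref{cl:matches}(i) and the Lipschitz property, the decrypted record is within $O(\|z-z_j\|+\delta_1)$ of $\rec_j$. Cleaning therefore returns the three names up to $O(\xi)$. If $\|z-z_j\|\le\delta_1$, the defect is $O(\delta_1^2+\xi)$. This proves (i).

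\emph{Far from all names.} For (ii), it remains to show that a defect of at most $2\delta^2$ forces $z$ to be within $\delta_2$ of a name. By tests 1 and 2, such a $z$ is within $O(\delta)$ of a binary tuple $z^*$ that has the index arrays of some $j\in[\ell]$ and has all body rows in $C_L$. By test 3, the computed queries are within $O(\delta)$ of valid ones. We take these to be the valid queries nearest to the exact output on $z^*$, so they depend only on $z^*$.

The returned ciphertext is then within $O(\delta)$ of $o_j$, and each returned key is within $O(\delta)$ of an admissible array. By sampling, a convex combination of labels is within $\delta$ of an average of $\lceil\delta^{-2}\rceil$ of them. So by Claim~\ref{cl:matches}(ii), the returned keys are within $O(\delta)$ of one of $(\polylog)^{O(K)}=2^{o(KL)}$ candidates. The candidates are determined by $z^*$ and the players' tables.

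Fix the tables, addresses, seeds and selections, and leave the tag functions random. For fixed $z^*$ and fixed candidate keys, test 4 requires $\Tag(z^*)\oplus\Tag(z_j)$ to be within $O(\delta)$ of a real tuple that does not depend on the tag functions. At most $2^{O(\delta)KL}$ binary tuples are that close. If $z^*$ and $z_j$ differ in $q$ rows, the tag difference is uniform on $qm$ bits. There are at most $2^{O(K)+qL}$ such $z^*$. If $\|z-z_j\|>\delta_2$, then $q\ge\delta_2^2n/4$. So the probability that some such $z$ passes the tests is at most
\[
\ell\cdot2^{o(KL)+O(\delta)KL}\sum_{q\ge\delta_2^2n/4}2^{-q(m-L)}=2^{-\Omega(KL)}.\qedhere
\]
\end{proof}

\subsection{Constructing the function}

We use the tube construction of Hirsch, Papadimitriou and Vavasis~\cite{HPV89}, adapted to the Euclidean norm in~\cite{Rub16}. Points are pushed forward on a path, and backward slightly farther away from it. Our version adds a two-dimensional clock, which avoids the need to treat corners.

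\paragraph{The path.}
A point is $X=(w,Z^0,Z^1)$, where $w\in\mathbb{R}^2$ and the \emph{registers} $Z^0,Z^1$ have the shape of names. The \emph{clock} at time $t\ge0$ is
\[
w(t)=\sin\big(\pi\min(t,\tfrac12)\big)\cdot(\cos\pi t,\ \sin\pi t).
\]
It follows a semicircle from the origin and then goes around the unit circle. It is $C^1$, with speed $\pi$ and curvature at most $2$, and $|w(t)|$ is nondecreasing.

The name $z_j$ is always kept in register $j\bmod2$. For $1\le j\le\ell+1$ and $|t-j|\le1/4$, the registers $Z(t)$ hold $z_{j-1}$ and $z_j$. They hold $z_0$ and $z_1$ on all of $[0,5/4]$, and they move linearly at the remaining times. Put
\[
p(t)=(w(t),Z(t)),\qquad v(t)=(w'(t)/\pi,\,0,\,0).
\]
For $0\le j\le\ell$, let $I_j=[j-\frac14,j+\frac54]\cap[0,\infty)$. On $I_j$, register $j\bmod2$ holds $z_j$ and the clock traces a simple arc. Let $\varphi_j$ be the piecewise linear function that is $1$ on $[j+\frac18,j+\frac78]$ and $0$ outside $(j-\frac18,j+\frac98)$, except that $\varphi_0=1$ on all of $[0,\frac78]$.

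\paragraph{The function.}
Let $\zeta>0$ be a constant that is much smaller than $\delta_1$, than the distances between $z_0,\dots,z_\ell$, and than the distance between codewords of $C_K\otimes C_L$. Let $\mu$ and $a$ be the piecewise linear functions with
\[
\mu(d)=\begin{cases}1&d\le2\zeta,\\0&d\ge3\zeta,\end{cases}
\qquad
a(d)=\begin{cases}\zeta/2&d\le\zeta,\\-\zeta/2&2\zeta\le d\le3\zeta,\\0&d\ge4\zeta.\end{cases}
\]
Given $X$, let $t_j\in I_j$ minimize $|w-w(t_j)|$, and put $d_j=\|X-p(t_j)\|$. Define
\begin{equation}\label{eq:F}
F(X)=p(0)+\sum_{j=0}^{\ell}\varphi_j(t_j)\Big(\mu(d_j)\big(p(t_j)-p(0)\big)+a(d_j)\,v(t_j)\Big).
\end{equation}

\begin{lemma}\label{lem:fixed}
If $\|F(X)-X\|\le\zeta/10$, then $\|Z^{\ell\bmod2}-z_\ell\|<4\zeta$.
\end{lemma}

\begin{proof}
Call $j$ \emph{active} if $\varphi_j(t_j)>0$ and $d_j<4\zeta$. Only active terms contribute to~\eqref{eq:F}. We must show that $\ell$ is active. Observe that
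\begin{equation}\label{eq:start}
\|X-p(0)\|\le0.6\zeta\quad\Longrightarrow\quad\text{$0$ is active and $d_0\le0.6\zeta$.}
\end{equation}
In particular some index is active, since otherwise $F(X)=p(0)$.

Next, all active indices have the same $t_j$. Suppose $j,j'$ are active and $t_j\le t_{j'}$. Their clock points are within $8\zeta$ of each other. So either $t_{j'}-t_j=O(\zeta)$, or $t_j\ge0.4$ and $t_{j'}-t_j$ is within $1/8$ of a positive even integer $2i$. In the second case $t_j\in I_{j'-2i}$. One register of $X$ is then within $4\zeta$ of both $z_{j'}$ and $z_{j'-2i}$, which is impossible. In the first case the two times are equal, because the bounded curvature makes the nearest point locally unique.

Call the common time $t$ and the common distance $d$. By the same local uniqueness, every $j$ with $\varphi_j(t)>0$ is active. Suppose that $\ell$ is not active. Then the active weights sum to one, and
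\[
X=p(0)+\mu(d)\big(p(t)-p(0)\big)+a(d)v(t)+Y,\qquad\|Y\|\le\zeta/10 .
\]
Since $w(t)$ is a nearest point, $\langle X-p(t),v(t)\rangle$ is zero if $t>0$, and at most zero if $t=0$. There are three cases.
\begin{itemize}[itemsep=2pt]
\item If $d\le2\zeta$, then $X-p(t)=a(d)v(t)+Y$. Hence $d\le0.6\zeta$ and $a(d)=\zeta/2$. The inner product is then positive, a contradiction.
\item If $d\ge3\zeta$ or $t=0$, then $\|X-p(0)\|\le0.6\zeta$. By~\eqref{eq:start} we are in the first case.
\item Otherwise the inner product is at most $-(1-\mu(d))\langle w(t),w'(t)\rangle/\pi-\zeta/2+\zeta/10$. This is negative, again a contradiction.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:circuit}
There are a constant $\xi>0$ and an array circuit such that, except with negligible probability, $e_\ell$ can be decoded from a fixed wire in every $\xi$-solution. Each player's tables occur only in that player's table gates, and the rest of the circuit depends only on the common input.
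\end{lemma}

\begin{proof}
We compute $F(X)$ up to $O(\xi)$ and feed it back into $X$. By Lemma~\ref{lem:fixed}, one array of $X$ is then within $4\zeta$ of $[e_\ell]$.

The term $j=0$ of~\eqref{eq:F} needs only the hard-wired $z_1$. A term $j\ge1$ is a function of $X$ and $(z_{j-1},z_j,z_{j+1})$, and this function depends only on the parity of $j$. It is a linear combination of these arrays and fixed ones. The coefficients are Lipschitz functions of $w$ and $d_j^2$, because $t_j$ is Lipschitz near the arc and the term vanishes elsewhere. So entrywise and averaging gates compute it.

For $b\in\{0,1\}$, run the circuit of Lemma~\ref{lem:read} on $Z^b$. Evaluate the function for parity $b$ on $(z^-,z^0,z^+)$. Multiply by $f$, and by the indicator that the index in $z^0$ has parity $b$, which Lemma~\ref{lem:tools}(c) provides. If $Z^b$ is within $4\zeta$ of some $z_j$ with $j\ge1$ of parity $b$, then Lemma~\ref{lem:read}(i) shows that we obtain term $j$ up to $O(\xi)$, and the other such terms vanish. Otherwise all such terms vanish, and Lemma~\ref{lem:read}(ii) shows that we obtain $O(\xi)$.
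\end{proof}

\section{The Game}\label{sec:game}

We now simulate the circuit of Lemma~\ref{lem:circuit} by an $O(M)\times O(N)$ game. As in~\cite{BPR16,Rub16}, each player controls many small agents, and Alth\"ofer's hide-and-seek game~\cite{Alt94} spreads the player's probability evenly among them.

\subsection{Layers}

An \emph{Alice-layer} consists of $n$ \emph{cells}. Each cell has a set of \emph{options}, with $O(M)$ options in the whole layer. A \emph{Bob-layer} has $m$ cells and $O(N)$ options. A \emph{profile} gives each cell a distribution over its options. The payoff of option $o$ of cell $i$ is a sum, over the other player's layers, of terms
\[
\E_k\ \E_{o'}\ u(i,o,k,o').
\]
Here $k$ is a uniform cell of the other layer, $o'$ is that cell's random option, and $u$ is a bounded function that depends on the two layers. The \emph{regret} of a layer is the average, over its cells, of the best payoff minus the expected payoff.

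Alice \emph{holds} an array if its row $i$ is a sum, over $O(1)$ of her layers, of the expectation of a fixed function of the option of cell $i$. Bob holds arrays by columns in the same way. Suppose Bob holds $Z$, and assign a vector $t(o)$ to each option $o$ of Alice's cell $i$. Up to a term that does not depend on $o$, the quantity $-\|t(o)-Z_i\|^2$ is a payoff of the allowed form. With this payoff we say that the cell \emph{imitates} row $Z_i$.

\begin{lemma}\label{lem:layers}
For every constant $\xi>0$ there are a constant $\epsilon_1>0$ and $O(1)$ layers, in which both players hold all the wires of the circuit, such that every profile with all regrets at most $\epsilon_1$ gives a $\xi$-solution. The matrix of a table gate affects only one player's payoffs.
\end{lemma}

\begin{proof}
We describe gates whose inputs are held by Bob and whose outputs are held by Alice. Transposed gates are symmetric, and entrywise identity gates copy arrays between the players. All errors below can be made arbitrarily small, by choosing first a fine grid and then a small $\epsilon_1$.

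\emph{Entrywise gates.} Cut the rows into a constant number of segments, so short that the inputs have at most $\sqrt M$ grid values on one segment. Use one layer per segment. Cell $i$ imitates its segment of the inputs by a grid vector, and outputs the gate's function of that vector. The squared error is $O(\epsilon_1)$ plus a term that tends to zero with the grid spacing.

\emph{Averaging gates.} Cell $i$ imitates the input row by a constant grid vector.

\emph{Code gates.} Cell $i$ imitates the input $Z_i$ by a member $v$ of $\cC_i$. The number $D'=\E\|v-Z_i\|^2$ equals $D$ plus the cell's regret. Since $v$ is binary, entrywise and averaging gates compute $D'$ from $\E v$ and $Z_i$. If $D\le\kappa_0^2$, then every member other than the nearest loses at least $8\kappa_0^2$, so their total probability is at most a constant times the regret. Hence $D'$ and $\chi(D')\E f_i(v)$ are correct up to a constant times the regret.

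\emph{Table gates.} In an auxiliary Bob-layer, cell $k$ chooses a column of class $k$, imitating the corresponding part of the input. The options of Alice's cell $i$ are the rows of class $i$, together with one \emph{null row} of label zero in each bucket. The \emph{score} of a true row is its expected fraction of ones on Bob's columns, and a null row has score $1-\tau/2$. The payoff is the score plus a large constant times the imitation payoff for the encoded name of the bucket. The output is the expected label. Cells without a class have a single option, with label zero.

Suppose the input is within $\delta$ of an encoded query. We may assume that $\delta$ is small, since otherwise nothing is required. Bob's cells put average probability $O(\delta^2+\epsilon_1)$ on wrong columns, so every score is within $\tau/4$ of its value for the query. In all but an $O(\delta^2)$ fraction of Alice's cells, options in wrong buckets lose at least $1$. In these cells, non-matches lose at least $\tau/4$ to the null row, and the null row loses at least $\tau/4$ to any perfect row. So inadmissible options have average probability $O(\delta^2+\epsilon_1)$, as required.
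\end{proof}

\subsection{Strategies}

An action consists of a \emph{type}, a \emph{content}, and a \emph{guess} of the other player's type. Each player has $O(1)$ types:
\begin{itemize}[itemsep=0pt]
\item one for each of the player's own layers, whose content is a cell and one of its options;
\item one for each of the other player's layers, whose content is a vector of signs indexed by the cells of that layer.
\end{itemize}
Alice has $O(M+2^m)=O(M)$ actions, and Bob has $O(N+2^n)=O(N)$.

\subsection{Utilities}

Let $\lambda_0>0$ be a small constant. Each utility is the sum of three parts.
\begin{itemize}[itemsep=2pt]
\item \emph{Types.} A player who guesses the other's type receives $1$ from the other.
\item \emph{Cells.} If one player plays cell $i$ of a layer and the other plays a sign vector $\sigma$ for that layer, the first pays the second $\lambda_0(\sigma_i-\E_{i'}\sigma_{i'})$.
\item \emph{Options.} If both play a cell and an option, each receives $\lambda_0^2$ times their own function $u$ for this pair of layers.
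\end{itemize}
Each player can write down their own payoff matrix from their input to \textsc{Encrypted-List}.

\subsection{Analysis}

A pair of mixed strategies gives a profile, by conditioning on each layer and cell. Cells of probability zero get an arbitrary distribution.

\begin{lemma}\label{lem:game}
In every $\lambda_0^3$-ANE, all layers have regret $O(\lambda_0)$.
\end{lemma}

\begin{proof}
We argue for Alice; Bob is symmetric.

Let her have $T$ types, and let $p$ be the largest probability of a type. Bob's guess affects only one term of his utility, so he guesses correctly with probability at least $p-\lambda_0^3$. By keeping her guess and choosing a uniform type, Alice would gain at least $p-1/T-O(\lambda_0)$. So every type has probability $1/T\pm O(\lambda_0)$.

Next fix one of her layers, and let $q$ be her conditional distribution on its cells. The best sign vector has $\sum_i\sigma_i(q_i-1/n)=\sum_i|q_i-1/n|$. Bob's sign vector affects only this term of his utility, so on average he is within $O(\lambda_0^2)$ of this value. By making $q$ uniform, Alice would gain $\Omega(\lambda_0)\sum_i|q_i-1/n|-O(\lambda_0^2)$. So $q$ is $O(\lambda_0)$-close to uniform.

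Finally, Alice's option affects only the third part of her utility. Apply the previous two paragraphs to Bob, who has $T'$ types. They show that this part equals $\lambda_0^2/T'$ times the layer payoff, up to $O(\lambda_0^3)$. Switching every cell of a layer to a best option gains at most $\lambda_0^3$. So the regret of the layer is $O(\lambda_0)$.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Choose $\xi$ by Lemma~\ref{lem:circuit}, then $\epsilon_1$ by Lemma~\ref{lem:layers}, and then $\lambda_0$ by Lemma~\ref{lem:game}. Rescale the utilities to $[0,1]$ and round them to a sufficiently fine constant precision. For an absolute constant $\epsilon>0$, and except with negligible probability over the instance, Alice can decode $e_\ell$ from her strategy in any $\epsilon$-ANE. By Theorem~\ref{thm:list}, a protocol with $\rho MN$ qubits finds an $\epsilon$-ANE of this random game with negligible probability.

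The game has dimensions at most $C_0M\times C_0N$ for an absolute constant $C_0$. To obtain an $M\times N$ game, run the construction with $\lfloor M/C_0\rfloor$, $\lfloor N/C_0\rfloor$ and $4C_0^2\rho$, and pad with duplicate actions. The bound remains $N^{O(1)}\rho^{\Omega(\log M)}$.
\end{proof}

For the upper bounds, take an exact equilibrium of an $M\times N$ game. Replace Bob's strategy by the empirical distribution of $k=O(\log M)$ samples, and Alice's by that of $O(\log N)$ samples. With positive probability, every pure strategy's payoff changes by at most $\epsilon/2$, so the result is an $\epsilon$-ANE~\cite{Alt94,LMM03}. Hence there are $k$ \emph{useful} columns with the following property. If Bob knows any set of columns of $A$ that includes them, he can find an $\epsilon$-ANE by himself and describe Alice's strategy in $O(\log M\log N)$ bits.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
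Rename the dimensions as $M\le N$, so that $\log M=\Theta(\log N)$, and let $\rho=c/(MN)\le\delta$. If $\rho\ge M^{-1/2}$ and $\delta$ is small enough, then $N^C\rho^{\kappa\log M}\le\rho^{(\kappa/2)\log M}$. If $\rho<M^{-1/2}$, apply Theorem~\ref{thm:tech} with $M^{-1/2}$. The resulting bound $2^{-\Omega(\log^2N)}$ is at most $\rho^{\Omega(\log N)}$, because $\rho\ge1/(MN)$. In particular, success probability $2/3$ needs $\Omega(MN)$ qubits. Sending $A$ takes $O(MN)$ bits.

For the matching protocol, first suppose that $c$ exceeds a large constant times $Mk$. Alice sends $t=\Theta(c/M)\ge2k$ random columns. They include the useful ones with probability at least $(t/2N)^k=\rho^{O(\log N)}$. For smaller $c$, the players guess their samples. This succeeds with probability $N^{-O(\log N)}=\rho^{O(\log N)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unbalanced}]
For the lower bound, apply Theorem~\ref{thm:tech} with $\rho=2^{-(C+1)\log N/(\kappa\log M)}$. This is at least $M^{-1/2}$ if $C'$ is large enough.

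For the upper bound, we use quantum walk search~\cite{Amb07,MNRS11}. If at least a $\mu$ fraction of the $t$-subsets of $N$ items are marked, it finds a marked subset with $O(t+\sqrt{t/\mu})$ queries to the items. Bob runs this search on the columns of $A$, and calls a set marked if it lets him find an $\epsilon$-ANE. Each query costs $O(M)$ qubits. With $t=\lceil N^{k/(k+1)}\rceil+k$ we have $\mu\ge N^{-k/(k+1)}$. (If $t>N/2$, Alice simply sends $A$.) The total cost is $O(MN^{1-1/(k+1)})$, which is $O(MN)\cdot2^{-\Omega(\log N/\log M)}$.
\end{proof}

\end{document}
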